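\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}

\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lin}{span}

\begin{document}

\title{Logarithmic forms on Milnor fibers of arrangements of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The monodromy of the Milnor fiber of any complex hyperplane arrangement
of rank $n$ fixes all logarithmic $p$-forms when $n\ge 7p$. For real
arrangements it is enough that $n>4p$, and this is sharp. Both
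statements come from a vanishing theorem for rank one local systems,
which also applies to abelian covers.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $\A$ be a central, essential arrangement of hyperplanes
$H=\ker l_H$ in $V=\C^n$, with complement $M=M(\A)$ and projective
complement $U=\bP(M)$. Its Milnor fiber is the hypersurface
$F=\{\prod_H l_H=1\}$. It is a long-standing problem to determine the
monodromy action and the mixed Hodge structure on $H^p(F)$.

Much is known for $p=1$; see Papadima and Suciu \cite{PS}. Xie, Yu, and
Zheng \cite{XYZ} recently proved that for $n\ge3$ the eigenvalues on
$H^1(F)$ have order at most five. In higher degrees, Budur and Saito
\cite{BS} computed the spectrum, which is an alternating sum over $p$.
There are also vanishing theorems for the associated local systems
\cite{Ko,ESV,Li,CDO,Xi}, which require conditions on the monodromy about
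intersections of hyperplanes.

We ask whether large rank alone forces vanishing. Two results point in
this direction. Pereira and Yuzvinsky \cite{PY} showed that a pencil with
irreducible general member and three completely reducible members
involves at most five variables. Settepanella \cite{Se} showed that in
the classical series of Coxeter arrangements the monodromy on $H^p(F)$
is eventually trivial. For arbitrary arrangements the last statement is
false already for $p=2$ (Example \ref{exm:h2}). We prove that it is true
for the top piece of the Hodge filtration, in a range linear in $n$.

A regular form on a smooth variety is \emph{logarithmic} if it has
logarithmic poles on one, hence on every, smooth compactification with
normal crossing boundary. Given weights $a=(a_H)\in\Q^\A$, put
$\Phi=\prod_H l_H^{a_H}$. Let $\Omega^p(\A,a)$ be the space of regular
$p$-forms $\omega$ on $M$ such that $\Phi\omega$ is logarithmic on a
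finite \'etale cover of $M$ where $\Phi$ is single-valued. This is the
$p$-th step of the Hodge filtration on $H^p(M,\LL_a)$, where $\LL_a$ is
the rank one local system with monodromy $\exp(-2\pi i a_H)$ about $H$.
Call $\A$ \emph{real} if the $l_H$ can be taken real in some coordinates.

\begin{thm}\label{thm:main}
Let $n\ge1$, and suppose that no weight $a_H$ is an integer. Then
$\Omega^p(\A,a)=0$ whenever $n\ge 7p$. If $\A$ is real, then
$\Omega^p(\A,a)=0$ whenever $n>4p$.
\end{thm}

The real statement is sharp for every $p$. The complex statement
therefore has the right order of growth, but we do not determine the
best constant, which lies between $4$ and $7$. For $p\ge2$ we know of no
published bound on $n$ in terms of $p$ that holds for all arrangements.
The theorem determines the extreme Hodge numbers of $H^p(F)$ in the
stated range. It does not compute the remaining ones.

The proof concentrates a nonzero form along an intersection of
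codimension at most $2p$, and then bounds the dimension of that
intersection by a theorem of Sylvester--Gallai type. This division into
two steps is modeled on the work of Kayal and Saraf \cite{KS} and of
Saxena and Seshadhri \cite{SS} on vanishing sums of products of linear
forms.

Section \ref{sec:proof} contains the proof of Theorem \ref{thm:main},
apart from a statement on vector configurations, which is established in
Section \ref{sec:sg}. Examples showing the limits of the theorem are in
Section \ref{sec:compare}. Milnor fibers are treated in Section
\ref{sec:mf}, and other abelian covers in Section \ref{sec:gen}.

\section{Proof of Theorem \ref{thm:main}}
\label{sec:proof}

We use the following standard properties of logarithmic forms on a
smooth variety $Y$; see \cite[\S3]{De}. They are preserved by pullback,
and a form is logarithmic if its pullback to a finite \'etale cover is.
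They are closed, and those of degree $p$ inject into $H^p(Y,\C)$, with
image the $p$-th step of the Hodge filtration. They satisfy the
K\"unneth formula. If $Y$ is the complement of a normal crossing divisor
in a smooth variety, then they have logarithmic poles along that
divisor. If the divisor is smooth, their residues are logarithmic forms
on it.

Adding integers to the weights multiplies $\Omega^p(\A,a)$ by a monomial
in the $l_H$, and affects none of the statements below. The space
$\Omega^0(\A,a)$ is spanned by $\Phi^{-1}$ if all weights are integers,
and is zero otherwise. Until Lemma \ref{lem:curves}, the weights are
arbitrary rational numbers.

An \emph{edge} is an intersection of hyperplanes of $\A$; we include $V$
and $0$. An edge $X$ gives two essential arrangements. The localization
$\A_X$ in $V/X$ consists of the hyperplanes containing $X$, with their
weights. The restriction $\A^X$ in $X$ consists of the intersections
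$H\cap X\neq X$, each weighted by the sum of the $a_H$ that give rise to
it. We omit these induced weights from the notation, and put
$a_X=\sum_{H\supseteq X}a_H$.

Fix a Hermitian inner product on $V$, and use it to identify quotients
with orthogonal complements. Write points of $V=V/X\oplus X$ as $(u,y)$,
and let $\rho_s(u,y)=(su,y)$. For $\omega\in\Omega^p(\A,a)$, define
\[
\spe_X\omega=\lim_{s\to0^+}s^{a_X}\rho_s^*\omega .
\]

\begin{lem}\label{lem:sp}
This limit exists on $M(\A_X)\times M(\A^X)$ and defines a linear map
\[
\spe_X:\Omega^p(\A,a)\to\bigoplus_{b+c=p}\Omega^b(\A_X)\otimes\Omega^c(\A^X).
\]
For edges $Y\subseteq X$ we have
$(\spe_X\otimes1)\spe_Y=(1\otimes\spe_Y)\spe_X$.
\end{lem}

\begin{proof}
Let $N$ be a common denominator of the weights, and put $s=\sigma^N$.
Then $\rho_s^*\Phi=\sigma^{Na_X}\widetilde\Phi$, where
\[
\widetilde\Phi=\prod_{H\supseteq X}l_H(u)^{a_H}
\prod_{H\not\supseteq X}l_H(\sigma^Nu,y)^{a_H}.
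\]
Consider the open set of triples $(\sigma,u,y)$ where none of these
linear forms vanishes, and its finite \'etale cover obtained by adjoining
$\widetilde\Phi$. The smooth divisor $\sigma=0$ covers
$M(\A_X)\times M(\A^X)$. On it, $\widetilde\Phi$ is a constant times the
product of the functions $\Phi$ of the two factors.

On the complement of this divisor, $\Phi\omega$ pulls back to a
logarithmic form $\eta$. Hence
\[
\frac{d\sigma}{\sigma}\wedge\eta=
\frac{d\sigma}{\sigma}\wedge\widetilde\Phi\,\sigma^{Na_X}\rho_s^*\omega
\]
is logarithmic. So $\widetilde\Phi\sigma^{Na_X}\rho_s^*\omega$ is regular
along $\sigma=0$. Its value there is a residue, and is therefore
logarithmic. The K\"unneth formula gives the first assertion.

For the second, write points of $V=V/X\oplus X/Y\oplus Y$ as $(u,x,y)$,
and let $\rho(u,x,y)=(s_1s_2u,s_2x,y)$ with $s_i=\sigma_i^N$. The same
argument, with $d\sigma_1\wedge d\sigma_2/\sigma_1\sigma_2$ in place of
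$d\sigma/\sigma$, shows that $s_1^{a_X}s_2^{a_Y}\rho^*\omega$ is regular
at $\sigma_1=\sigma_2=0$ for general $(u,x,y)$. Its two iterated limits
therefore agree. Letting $s_2\to0$ first gives
$(\spe_X\otimes1)\spe_Y\omega$. Letting $s_1\to0$ first gives
$(1\otimes\spe_Y)\spe_X\omega$, because $\spe_X\omega$ is homogeneous of
degree $-a_X$ in $u$.
\end{proof}

Write $\spe_X^{b,c}$ for the components of $\spe_X$, and
$\spe_{X,Y}^{b,c,d}$ for those of the composite in Lemma \ref{lem:sp}.
The two descriptions of the composite give
\begin{equation}\label{eqn:trans}
\spe_{X,Y}^{b,c,d}\omega\ne0\quad\Longrightarrow\quad
\spe_X^{b,c+d}\omega\ne0\ \text{ and }\ \spe_Y^{b+c,d}\omega\ne0 .
\end{equation}

The next lemma adapts to logarithmic forms an idea of Libgober \cite{Li}
and of Cohen, Dimca, and Orlik \cite{CDO}: below the top degree, it is
enough to examine the edges in a single hyperplane. We use the
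Bogomolov--Sommese theorem \cite[Corollary 6.9]{EV}. It states that if
$B$ is a normal crossing divisor on a projective manifold $T$, and
$\mathcal N$ is a line bundle of Iitaka dimension greater than $q$, then
$H^0(T,\Omega_T^q(\log B)\otimes\mathcal N^{-1})=0$.

\begin{lem}\label{lem:one}
Let $H\in\A$, let $p\le n-2$, and let $\omega\in\Omega^p(\A,a)$ be
nonzero. Then $\spe_X\omega\neq0$ for some nonzero edge $X\subseteq H$.
\end{lem}

\begin{proof}
The form $l_H$ splits $M$ as $U\times\C^*$. By the K\"unneth formula,
the sum of all the weights is an integer, which we may take to be $0$.
Then $\omega=\omega_0+d\log l_H\wedge\omega_1$, where the $\omega_i$ are
forms on $U$ with $\Phi\omega_i$ logarithmic. Put $\omega'=\omega_1$ if
this is nonzero, and $\omega'=\omega$ otherwise. Let $q\le p$ be the
degree of $\omega'$. The form $\omega_1$ is the contraction of $\omega$
with the Euler field, and this contraction commutes with every
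$\rho_s^*$. It is thus enough to prove the assertion for $\omega'$.

Let $Z\to\bP(V)$ be obtained by blowing up all the projectivized edges,
in order of increasing dimension. Then $D=Z\setminus U$ has normal
crossings, with one component $D_X$ for each edge $X\ne0,V$. The
preimage of $\bP(H)$ is the union of the $D_X$ with $X\subseteq H$. Let
$\alpha_X\in\Q$ be the order along $D_X$ of $\Phi\omega'$, regarded as a
multivalued section of $\Omega_Z^q(\log D)$. Near a general point of
$D_X$, this divisor has equation $u_1/y_1=0$, and the forms
\[
d\log(u_1/y_1),\qquad d(u_i/u_1),\qquad d(y_j/y_1)\qquad(i,j>1)
\]
are a frame of $\Omega^1_Z(\log D)$ invariant under $\rho_s$. It follows
that $\alpha_X\ge0$, and that $\alpha_X>0$ if $\spe_X\omega'=0$.

Suppose that $\alpha_X>0$ for all nonzero $X\subseteq H$. Take a
connected finite \'etale cover of $U$ on which $\Phi$ is single-valued.
Compactify it to a projective manifold $T$ mapping to $Z$, with normal
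crossing boundary $B$. Let $B'\subseteq B$ be the reduced preimage of
$\bP(H)$. Locally on $Z$, the form $\Phi\omega'$ is
$\prod z_X^{\alpha_X}$ times a section of $\Omega_Z^q(\log D)$, where
$z_X$ is an equation of $D_X$. So it pulls back to a nonzero section of
$\Omega^q_T(\log B)(-B')$. But $B'$ supports the pullback of a
hyperplane under a generically finite map, so its Iitaka dimension is
$n-1>q$. This contradicts the Bogomolov--Sommese theorem.
\end{proof}

\begin{prop}\label{prop:local}
For every nonzero $\omega\in\Omega^p(\A,a)$ there is an edge $X$ with
$\codim X\le2p$ and $\spe_X^{p,0}\omega\ne0$.
\end{prop}

\begin{proof}
Suppose first that all weights are integers, so that we may take $a=0$.
By Brieskorn's theorem \cite{Br}, $\omega=\sum_{\codim X=p}\omega_X$,
where $\omega_X$ is a combination of products of forms $d\log l_H$ with
$H\supseteq X$. Now $\spe_X$ sends $d\log l_H$ to $d\log l_H\otimes1$ if
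$H\supseteq X$, and to $1\otimes d\log(l_H|_X)$ otherwise. Hence
$\spe_X^{p,0}\omega=\omega_X\otimes1$, which is nonzero for some $X$.

In general we use induction on $n$. We may assume that some $a_H$ is not
an integer, so $p\ge1$. The K\"unneth formula for $M=U\times\C^*$ shows
that $\omega$ is homogeneous of degree $-\sum a_H$. Thus
$\spe_0\omega=\omega\otimes1$, and if $n\le2p$ we take $X=0$.

Otherwise $n\ge p+2$. By Lemma \ref{lem:one},
$\spe_{X_1}^{b,p-b}\omega\ne0$ for some $b$ and some nonzero edge
$X_1\subseteq H$. Since $a_H\notin\Z$, we have $\Omega^0(\A_{X_1})=0$,
so $b\ge1$.

Apply the induction hypothesis to $\A_{X_1}$, after contracting the
second tensor factor with a suitable linear functional. It gives an edge
$X_2\supseteq X_1$ with $\codim X_2\le2b$ and
$\spe_{X_2,X_1}^{b,0,p-b}\omega\ne0$. By \eqref{eqn:trans},
$\spe_{X_2}^{b,p-b}\omega\ne0$. As $b\ge1$, we have $X_2\ne V$.

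We may therefore apply the induction hypothesis to $\A^{X_2}$ in the
same way. It gives an edge $X\subseteq X_2$, of codimension at most
$2(p-b)$ in $X_2$, with $\spe_{X_2,X}^{b,p-b,0}\omega\ne0$. Then
$\codim X\le2p$, and $\spe_X^{p,0}\omega\ne0$ by \eqref{eqn:trans}.
\end{proof}

\begin{lem}\label{lem:curves}
Suppose that no weight is an integer. Suppose also that in some linear
coordinates $(u,x_1,\dots,x_t)$ on $V$, each $l_H$ involves at most one
of the $x_i$, and each $x_i$ occurs in some $l_H$. Then
$\Omega^p(\A,a)=0$ for $p<t$.
\end{lem}

\begin{proof}
The hyperplanes involving $x_i$ are graphs $x_i=g(u)$ of distinct linear
functions. Let $S$ be the dense open set of those $u$ at which, for each
$i$, these functions take distinct values, and at which the forms $l_H$
depending only on $u$ are nonzero. The part $M_S$ of $M$ over $S$ is a
locally trivial fibration. Its fiber is a product of $t$ punctured
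lines, and $\LL_a$ is nontrivial on each factor. By the K\"unneth
formula, the fiber has no cohomology in degrees below $t$. By the Leray
spectral sequence, neither has $M_S$. But a nonzero logarithmic form
restricts to a nonzero logarithmic form on a dense open set, so
$\Omega^p(\A,a)$ injects into $H^p(M_S,\LL_a)$.
\end{proof}

Let $E$ be a finite set of pairwise nonproportional nonzero vectors. A
subset of $E$ is \emph{elementary} if it is linearly independent and its
span contains no other element of $E$.

\begin{prop}\label{prop:sg}
Suppose that $E$ spans a vector space of dimension $r\ge1$.
\begin{enumerate}
\item[(a)] Over $\mathbb R$, it has an elementary subset of size $t\ge r/2$.
\item[(b)] Over $\C$, it has an elementary subset of size $t>r/5$.
\end{enumerate}
\end{prop}

Part (a) is the theorem of Hansen \cite{Ha} and of Bonnice and Edelstein
\cite{BE}. Part (b) is proved in Section \ref{sec:sg}.

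\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\omega\in\Omega^p(\A,a)$ be nonzero, so that $p\ge1$. Choose $X$ as
in Proposition \ref{prop:local}, and put $r=\dim X$. Then $n\le2p+r$,
and we may assume $r\ge1$. Take an elementary subset, of size $t$, of
the set of linear forms defining $\A^X$. Let $Y\subseteq X$ be its common
kernel.

The map $\spe_Y$ is injective on $\Omega^0(\A^X)$, since it takes a
monomial in linear forms to a nonzero monomial. Hence
$\spe_{X,Y}^{p,0,0}\omega\ne0$. By \eqref{eqn:trans},
$\Omega^p(\A_Y)\neq0$.

Extend the $t$ chosen forms to linear forms $x_1,\dots,x_t$ on $V$.
Together with coordinates $u$ on $V/X$, they are coordinates on $V/Y$.
Since the subset is elementary, each $l_H$ with $H\supseteq Y$ restricts
on $X$ to a multiple of a single $x_i$. So Lemma \ref{lem:curves} applies
to $\A_Y$, and $t\le p$. Proposition \ref{prop:sg} now gives $r<5p$, and
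$r\le2p$ if $\A$ is real. Thus $n<7p$, and $n\le4p$ if $\A$ is real.
\end{proof}

\section{Proof of Proposition \ref{prop:sg}(b)}
\label{sec:sg}

The published complex bounds known to us require $r$ to be exponential
in $t$; see Dvir, Saraf, and Wigderson \cite{DSW1}, and Geelen and
Kroeker \cite{GK}. We choose the vectors one at a time, passing to the
quotient after each choice. The choices are controlled by masses that
come from the principal partition of a matroid; see Fujishige \cite{Fu}.
We combine these with the isotropic position of Barthe \cite{Ba} and
Forster \cite{Fo}, which was applied to dependent tuples of vectors in
\cite{DSW2}.

Let $(v_i)_{i\in E}$ be a finite family of complex vectors, in which
zeros and repetitions are now allowed. Let $\rk S$ be the dimension of
the span of the members indexed by $S$. For $\theta\ge0$, the function
$\rk S-\theta|S|$ is submodular, so it has a largest minimizer
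$E(\theta)$. This set contains every member lying in its span. The set
$E(0)$ indexes the zero vectors, and $E(1)=E$.

Suppose that $g,g'$ are submodular and $g-g'$ is nondecreasing. If $S$
and $S'$ are their largest minimizers, then $S\subseteq S'$, because
\begin{equation}\label{eqn:mono}
g'(S\cup S')-g'(S')\le g(S\cup S')-g(S')\le g(S)-g(S\cap S')\le0 .
\end{equation}
In particular, $E(\theta)$ increases with $\theta$. It is continuous from
the right, since a limit of minimizers is a minimizer. Define the
\emph{mass} of $i$ by $\mu_i=\min\{\theta: i\in E(\theta)\}$.

Let $\theta_1<\dots<\theta_k$ be the positive masses. Put $E_0=E(0)$,
$E_l=E(\theta_l)$, and $W_l=\lin E_l/\lin E_{l-1}$. Both $E_{l-1}$ and
$E_l$ are minimizers for $\theta=\theta_l$. Therefore
\begin{equation}\label{eqn:stable}
\rk(S\cup E_{l-1})-\rk E_{l-1}\ge\theta_l|S|
\qquad\text{for }S\subseteq E_l\setminus E_{l-1},
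\end{equation}
with equality for $S=E_l\setminus E_{l-1}$. Summing these equalities
gives $\sum_i\mu_i=\rk E$.

\begin{lem}\label{lem:quot}
On passing to the quotient by a nonzero member $v_i$, no mass increases,
and the total mass decreases by $1$.
\end{lem}

\begin{proof}
The rank of $S$ drops by $1$ if $v_i\in\lin S$, and is unchanged
otherwise. This drop is a nondecreasing function of $S$, so
\eqref{eqn:mono} shows that each $E(\theta)$ can only grow. The total
mass is the rank.
\end{proof}

\begin{lem}\label{lem:iso}
For each $\varepsilon>0$ there is a Hermitian inner product on
$\bigoplus_lW_l$, with orthogonal summands, that has the following
property. For $i\in E_l\setminus E_{l-1}$, let $e_i$ be the image of
$v_i$ in $W_l$, scaled to length one, and put
$c_{ij}=|\langle e_i,e_j\rangle|^2$. Then
\[
\sum_{j\notin E_0}\mu_jc_{ij}\le1+\varepsilon
\qquad\text{for all }i\notin E_0.
\]
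\end{lem}

\begin{proof}
Fix $l$, and write the images of the $v_j$, $j\in E_l\setminus E_{l-1}$,
as columns $w_j$ in a basis of $W_l$. By \eqref{eqn:stable} and
Edmonds' description of the matroid base polytope \cite{Ed}, the vector
$(\theta_l,\dots,\theta_l)$ is a convex combination of indicator vectors
of bases chosen among the $w_j$. For real $s_j$, put
$G(s)=\sum_j\exp(s_j)w_jw_j^*$. By the Cauchy--Binet formula,
$\log\det G(s)-\theta_l\sum_js_j$ is bounded below. So it has points with
arbitrarily small gradient. At such a point, the numbers
$\tau_j=\exp(s_j)w_j^*G(s)^{-1}w_j$ are as close to $\theta_l$ as we
wish. For the inner product defined by $G(s)^{-1}$, we have
$\sum_j\tau_j|\langle w,e_j\rangle|^2=|w|^2$ for all $w\in W_l$. Take
$w=e_i$.
\end{proof}

Call $i$ \emph{single} if $v_i$ is nonzero and is proportional to no
other nonzero member. Let $S$ be the set of single indices. Call two
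distinct $i,j\in S$ \emph{linked} if the plane spanned by $v_i$ and $v_j$
contains a third nonzero member.

\begin{lem}\label{lem:link}
If $S\ne\emptyset$, there is an $i\in S$ such that the indices linked to
$i$ have total mass less than $4$.
\end{lem}

\begin{proof}
Let $P$ be a plane spanned by a linked pair. Let $T$ index the nonzero
members in $P$, so that $|T|\ge3$, and put $S_P=S\cap T$. We claim that
\begin{equation}\label{eqn:plane}
\sum_{i\in S_P}\ \sum_{j\in S_P\setminus\{i\}}\mu_i\mu_j\le4R,
\qquad\text{where }
R=\sum_{i\in S_P}\ \sum_{j\in T\setminus\{i\}}\mu_i\mu_jc_{ij}.
\end{equation}
Let $\theta_l$ be the largest mass on $T$. The image of $P$ in $W_l$ has
dimension one or two.

Suppose it has dimension one. Then $c_{ij}=1$ for all $i,j\in T$ of mass
$\theta_l$, so such pairs contribute at most $R$ to the left side. The
members of smaller mass lie on the line $P\cap\lin E_{l-1}$. If one of
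them, say $j$, is single, then it is the only one. In that case, each
$i\in S_P\setminus\{j\}$ has a companion $h\in T\setminus\{i,j\}$, and
$\mu_hc_{ih}=\theta_l>\mu_j$. So the ordered pairs involving $j$
contribute at most $2R$, and \eqref{eqn:plane} holds.

Suppose it has dimension two. Then all masses on $T$ equal $\theta_l$.
For any $k$ unit vectors in a plane, the operator $\sum e_ie_i^*$ has
trace $k$ and rank at most two, so its square has trace at least
$k^2/2$. Thus, summing over ordered pairs among these vectors,
\[
\sum_{i\ne j}c_{ij}\ge k(k-2)/2 .
\]
If $k=|S_P|\ge3$, the right side is at least $k(k-1)/4$, which gives
\eqref{eqn:plane}. If $S_P=\{i,j\}$, choose $h\in T\setminus S_P$. The
case $k=3$ gives $c_{ij}+c_{ih}+c_{jh}\ge3/4$. Hence
$4R\ge3\theta_l^2$, while the left side of \eqref{eqn:plane} is
$2\theta_l^2$. This proves the claim.

A single member and another nonzero member lie in exactly one plane. Sum
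\eqref{eqn:plane} over $P$, apply Lemma \ref{lem:iso}, and let
$\varepsilon\to0$. Since $c_{ii}=1$, we obtain
\[
\sum_{i\in S}\mu_i\sum_{j\text{ linked to }i}\mu_j
\le4\sum_{i\in S}\mu_i(1-\mu_i)<4\sum_{i\in S}\mu_i .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sg}(b)]
Let $\Psi$ denote the total mass of the single indices. At the start all
indices are single, so $\Psi=r$. As long as there is a single index,
choose $i$ as in Lemma \ref{lem:link} and pass to the quotient by $v_i$.
The only member that becomes zero is $v_i$. Every other single index not
linked to $i$ stays single. Discarding the indices linked to $i$ lowers
$\Psi$ by less than $4$. By Lemma \ref{lem:quot}, the change of masses,
including the loss of $\mu_i$, lowers it by at most $1$ more.

The process ends when $\Psi=0$, so it takes $t>r/5$ steps. The $t$
chosen vectors are independent, and they are the only members that have
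become zero. Hence they form an elementary subset.
\end{proof}

\section{Comparison}
\label{sec:compare}

The theorems of \cite{Ko,ESV,Li,CDO} give vanishing of all the cohomology
of $U$ below the top degree, under conditions on the sums $a_X$. Theorem
\ref{thm:main} puts no condition on edges of codimension greater than
one. In exchange, it applies to a shorter range of degrees and to one
step of the Hodge filtration. Two examples show that both restrictions
are needed, even for the local systems of Milnor fibers.

\begin{exm}\label{exm:sharp}
The reflection arrangement of type $D_4$ is defined by $T_1T_2T_3$, where
\begin{gather*}
T_1=(x_1^2-x_2^2)(x_3^2-x_4^2),\qquad
T_2=(x_1^2-x_3^2)(x_4^2-x_2^2),\\
T_3=(x_1^2-x_4^2)(x_2^2-x_3^2).
\end{gather*}
These lie in a well-known pencil, see \cite{PY}: we have
$T_1+T_2+T_3=0$. So $z=-T_1/T_3$ maps $M$ to $\C\setminus\{0,1\}$. The
form
\[
\bigl(z(1-z)\bigr)^{-2/3}dz=(T_1T_2T_3)^{1/3}\,\frac{T_3}{T_1T_2}\,dz
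\]
is pulled back from a holomorphic form on an elliptic curve. Hence
$\Omega^1(\A,a)\ne0$ when all weights are $1/3$. The product of $p$
copies is a real arrangement of rank $4p$ with $\Omega^p(\A,a)\ne0$. It
has $12p$ hyperplanes, so this form lives on its Milnor fiber, where it
is an eigenvector of the monodromy with eigenvalue of order three.
\end{exm}

\begin{exm}\label{exm:h2}
For $d\ge2$ and $n\ge3$, let $\A$ be defined by
$\prod_{i=1}^{n-1}(y_i^d-x^d)$, and let all weights be $1/d$. Put
$S=M\cap\{x=0\}=(\C^*)^{n-1}$. The local system $\LL_a$ is trivial on
$S$. The complement $M\setminus S$ is the product of $\C^*$ and $n-1$
punctured lines, on each of which $\LL_a$ is nontrivial. Thus
$H^1(M\setminus S,\LL_a)=0$, and the Gysin map
$\C=H^0(S,\LL_a)\to H^2(M,\LL_a)$ is injective. So in every rank $n\ge3$,
the monodromy on $H^2(F)$ can have an eigenvalue of any order $d\ge2$.
\end{exm}

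\section{An application to Milnor fibers}
\label{sec:mf}

Let $m=|\A|$, $Q=\prod_Hl_H$, and $\tau=\exp(2\pi i/m)$. The monodromy
$h$ of $F$ is multiplication by $\tau$, and $F/\langle h\rangle=U$. Write
$H^p(F)=H^p(U)\oplus H^p(F)_{\ne1}$ for the resulting decomposition of
mixed Hodge structures. By \cite{Br}, $H^p(U)$ is spanned by products of
logarithmic $1$-forms and has type $(p,p)$.

\begin{thm}\label{thm:mf}
Let $p\ge1$. Suppose that $n\ge7p$, or that $\A$ is real and $n>4p$.
\begin{enumerate}
\item[(a)] Every logarithmic $p$-form on $F$ is pulled back from $U$.
The space of these forms has dimension $b_p(U)$, which is determined by
the intersection lattice.
\item[(b)] The Hodge types $(i,j)$ occurring in $H^p(F)_{\ne1}$ satisfy
$1\le i,j\le p-1$.
\item[(c)] A smooth projective compactification of $F$ has no nonzero
holomorphic $p$-form.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\eta$ be a logarithmic $p$-form on $F$ with $h^*\eta=\tau^k\eta$,
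where $0<k<m$. Pull it back to the cover $\{(x,s):s^m=Q(x)\}$ of $M$ by
$(x,s)\mapsto x/s$. Then $s^k\eta$ descends to $M$, and lies in
$\Omega^p(\A,a)$ for the constant weight $-k/m$. By Theorem
\ref{thm:main}, $\eta=0$. This proves (a).

As $F$ is smooth, the types occurring in $H^p(F)$ satisfy $i,j\le p$ and
$i+j\ge p$; see \cite{De}. In $H^p(F)_{\neq1}$, part (a) excludes $i=p$,
and complex conjugation excludes $j=p$. This gives (b).

A holomorphic $p$-form on a compactification restricts to a logarithmic
form whose class lies in $W_pH^p(F)$. By (a), this class lies in
$H^p(U)$, which is pure of weight $2p$. So the form is zero.
\end{proof}

By Example \ref{exm:sharp}, all three statements fail for a real
arrangement of rank $4p$. For $p=2$, the theorem and the Lefschetz
theorem on $(1,1)$-classes give the following.

\begin{cor}
Suppose that $n\ge14$, or that $\A$ is real and $n\ge9$. Then
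$H^2(F)_{\ne1}$ is pure of type $(1,1)$, and the second cohomology of
every smooth projective compactification of $F$ is spanned by classes of
divisors.
\end{cor}

\section{Generalizations}
\label{sec:gen}

For holomorphic forms, the Milnor fiber can be replaced by any finite
abelian cover of $U$. Let $T$ be a smooth projective compactification of
a connected cover with abelian Galois group $G$. The group $G$ acts
birationally on $T$, and hence on $H^0(T,\Omega_T^p)$. For a character
$\chi$ of $G$, let $\A_\chi$ be the set of hyperplanes on whose meridians
$\chi$ is nontrivial.

\begin{thm}
Let $p\ge1$. If $\chi$ occurs in $H^0(T,\Omega^p_T)$, then $\A_\chi$ has
rank less than $7p$. If $\A$ is real, then $\A_\chi$ has rank at most
$4p$.
\end{thm}

\begin{proof}
A nonzero $\chi$-eigenform descends to a holomorphic form on a smooth
projective model of the quotient of the cover by $\ker\chi$. Since
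$\bP(V)$ has no such form, $\A_\chi\ne\emptyset$. This quotient extends
to an \'etale cyclic cover of $\bP(M(\A_\chi))$, on which the form is
logarithmic. Write $M(\A_\chi)=M(\B)\times\C^{n-r}$, with $\B$ essential
of rank $r$. The only logarithmic forms on $\C^{n-r}$ are the constants.
By the K\"unneth formula, $\Omega^p(\B,a)\ne0$ for weights $a$
corresponding to $\chi$, none of which is an integer. Now apply Theorem
\ref{thm:main} to $\B$.
\end{proof}

The proof shows that every holomorphic $p$-form on $T$ is a sum of forms
pulled back from cyclic covers attached to localizations $\A_X$ with
$\codim X<7p$. This bound depends neither on the arrangement nor on the
cover.

\end{document}
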